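\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Dissipation times on surfaces of higher genus]{On the dissipation time of steady incompressible flows on surfaces of higher genus}
\author{Claude}
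\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the time that a steady incompressible flow on a closed surface of genus $g\geq2$ needs to dissipate every mean-free passive scalar, when the diffusivity $\nu$ is small. For a typical smooth minimal flow with non-degenerate saddles this time is $\nu^{-\frac{g+1}{3g}+o(1)}$, and for a typical translation flow it is $\nu^{-\frac{g+2}{3g}+o(1)}$. These flows are weakly mixing but not mixing. The exponents come from a general formula, which expresses the dissipation time through a lattice minimum in the cohomology of the surface, evaluated at one point of a Teichm\"uller geodesic.

The formula also gives the exponent for almost every direction on a Veech surface, in terms of the degree of the trace field, and for pseudo-Anosov directions, in terms of the degree of the dilatation.
\end{abstract}

\maketitle

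\section{Introduction}
A substance that diffuses slowly and is stirred by an incompressible flow can reach equilibrium long before diffusion alone would bring it there. The size of this gain is understood for shear flows and for several chaotic flows. Much less is known for flows that are ergodic without being mixing. This article treats a classical family of such flows, the steady area-preserving flows on surfaces.

Let $M$ be a closed, connected, oriented Riemannian surface of genus $g$, and let $u$ be a smooth, time-independent, divergence-free vector field on $M$. A passive scalar with diffusivity $\nu\in(0,1)$ solves
\begin{equation}\label{eq:AD}
\de_tf+u\cdot\nabla f=\nu\Delta f,\qquad f(0)=f^{in}.
\end{equation}
We study the \emph{dissipation time}
\begin{equation}\label{eq:tau}
\tau_\nu=\inf\Big\{t>0:\ \|f(t)\|_{L^2}\leq\tfrac12\|f^{in}\|_{L^2}\ \text{ for every mean-free }f^{in}\in L^2\Big\}.
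\end{equation}
By the Poincar\'e inequality, $\tau_\nu=O(\nu^{-1})$ for every $u$.

\subsection{Steady flows on surfaces}
If $\Omega$ is the area form, then $\alpha=-\iota_u\Omega$ is a closed $1$-form, the \emph{flux form}, and the orbits of $u$ are its leaves. A closed orbit lies in a cylinder of closed orbits. This produces a smooth first integral, and then $\tau_\nu$ has order $\nu^{-1}$. At the other extreme are the \emph{minimal} flows, in which every orbit other than a zero of $u$ is dense. For $g\geq2$, minimality is typical in a non-empty open set of flows whose zeros are non-degenerate saddles.

Such a flow is a singular time change of a \emph{translation flow} \cite{Calabi,Katok73}. By this we mean the unit-speed vertical flow on a flat surface with cone points, defined by a holomorphic $1$-form $\omega=\dd x+i\,\dd y$. Translation flows are never mixing \cite{Katok80}, and for $g\geq 2$ almost all of them are weakly mixing \cite{AF}. Typical smooth minimal flows with non-degenerate saddles are likewise weakly mixing \cite{U09} and not mixing \cite{U11}.

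\subsection{Enhanced dissipation without mixing}
Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ} proved that $\tau_\nu=o(\nu^{-1})$ if and only if $u\cdot\nabla$ has no non-constant eigenfunction in $H^1$. This covers the smooth flows above, but gives no rate. Rates of mixing were converted into upper bounds on $\tau_\nu$ in \cite{CZDE,FI}, and \cite{FI} also admits rates of weak mixing. For translation flows such rates are available, with small non-explicit exponents \cite{Forni,BS}. However, these flows are discontinuous, so they lack the $H^1$ bounds used in \cite{CZDE,FI}. For planar Hamiltonian flows, where one looks at data with zero average on streamlines, the rate of enhanced dissipation is at most of order $\nu^{1/3}$ \cite{BCZM}.

The return maps of our flows are interval exchanges. Their interaction with diffusion is known as cutting and shuffling, and has been studied numerically \cite{ANK,WC}. To our knowledge, the order of $\tau_\nu$ was not known for any weakly mixing flow in these two classes.

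\subsection{The problem}
Given a typical minimal flow on a surface of genus $g\geq2$, decide whether $\tau_\nu$ obeys a power law, and find the exponent.

\subsection{The main results}
Our central result is Theorem \ref{thm:main}, which computes $\tau_\nu$ up to a factor $\nu^{o(1)}$ in terms of a lattice minimum. Its consequences are summarized here.

\medskip
\noindent\textbf{Smooth flows} [Theorem \ref{thm:smooth}]. Consider smooth minimal flows with non-degenerate zeros in genus $g\geq2$. For almost every flux and almost every time change,
\[
\tau_\nu=\nu^{-\frac{g+1}{3g}+o(1)}.
\]

\medskip
\noindent\textbf{Translation flows} [Theorem \ref{thm:flat}]. For almost every translation surface in any stratum of genus $g$, with the flat Laplacian,
\[
\tau_\nu=\nu^{-\frac{g+2}{3g}+o(1)}.
\]
There is a similar law for every ergodic $SL_2(\R)$-invariant probability measure.

\begin{remark}
The exponents depend only on the genus. In genus two they are $1/2$ and $2/3$, and both decrease to $1/3$ as $g\to\infty$. Smooth flows dissipate faster because each passage near a saddle shears the scalar.
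\end{remark}

\noindent\textbf{Veech surfaces} [Corollary \ref{cor:veech}]. If the trace field has degree $k$, then $\tau_\nu=\nu^{-\frac{k+2}{3k}+o(1)}$ in almost every direction. For the regular octagon with opposite sides glued, the exponent is $2/3$.

\medskip
\noindent\textbf{Pseudo-Anosov directions} [Theorem \ref{thm:pA}]. If the dilatation has algebraic degree $n$, then $\tau_\nu=\nu^{-\frac{n+4}{3n}+o(1)}$.

\begin{remark}
The mechanism is the following. In time $T=\nu^{-1/3}$, a particle diffuses a distance $1/T$ across the streamlines, and this is also the spacing between the strands of an orbit of length $T$. After that time, only oscillations along the flow can survive. An oscillation survives if its phase almost closes up along every cycle of the surface, which is a problem of simultaneous Diophantine approximation. This is a viscous counterpart of Veech's criterion for eigenvalues \cite{Veech}. Diophantine approximation also governs the spectral gap of the overlapping cycles shuffle \cite{APW}.
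\end{remark}

\begin{remark}
We do not determine the factors $\nu^{o(1)}$, and we do not treat smooth flows with degenerate saddles.
\end{remark}

\subsection{Plan of the article}
Section \ref{sec:general} puts both classes of flows in one framework and proves the formula for $\tau_\nu$. Two estimates needed only for smooth flows are postponed to Section \ref{sec:saddles}. The lattice minimum is evaluated for translation flows in Section \ref{sec:flat}, and for smooth flows in Section \ref{sec:smooth}.

\section{The general result}\label{sec:general}
We work in flat coordinates, in which the streamlines are vertical. The two classes of flows then differ only in the weight of the invariant measure.

\subsection{The functional setting}\label{sub:setting}
Let $\omega=\dd x+i\,\dd y$ be a holomorphic $1$-form on $M$, with zero set $\Sigma$ and unit flat area. Integrals and norms $\|\cdot\|_p$ refer to $\dd x\,\dd y$. We write $\nabla=(\de_x,\de_y)$, and $\sd$ for the flat distance to $\Sigma$. Let $A$ be a measurable, bounded, uniformly positive field of real symmetric $2\times2$ matrices. We consider two kinds of weights $\rho$:
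\begin{itemize}
\item[(T)] $\rho=1$;
\item[(S)] $g\geq2$, the zeros of $\omega$ are simple, and $\rho\,\dd x\wedge\dd y$ is a smooth area form on $M$.
\end{itemize}
Set $\cH=L^2(\rho\,\dd x\,\dd y)$. The equation we study is
\begin{equation}\label{eq:weak}
\int\rho\,\de_tf\,\bar\phi+\int\de_yf\,\bar\phi+\nu\int A\nabla f\cdot\nabla\bar\phi=0,\qquad\forall\phi\in H^1(M).
\end{equation}
The middle term is antisymmetric. Hence \eqref{eq:weak} defines a contraction semigroup $\e^{-tL}$ on $\cH$, which preserves the mean and obeys the maximum principle. We define $\tau_\nu$ by \eqref{eq:tau}, with the norm and the mean of $\cH$.

Case (T) with $A=I$ is the translation flow with flat diffusion. Case (S) contains \eqref{eq:AD} for $u=\rho^{-1}\de_y$ and any smooth metric with area form $\rho\,\dd x\wedge\dd y$. Indeed, the Dirichlet integral is conformally invariant, and any two smooth metrics are comparable.

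In case (S), near a zero we have $x+iy=z^2$ in a holomorphic coordinate $z$, and $\rho\,\sd$ is a smooth positive function of $z$. Therefore
\begin{equation}\label{eq:rho}
\rho\asymp\sd^{-1},\qquad|\nabla\rho|\lesssim\sd^{-2},\qquad\int_{\{\rho>K\}}\rho\lesssim K^{-1},
\end{equation}
and near each zero there is $c_0>0$ such that
\begin{equation}\label{eq:rhox}
\de_x\rho=-c_0\,x\,\sd^{-3}+O(\sd^{-3/2}).
\end{equation}
In both cases $\|f\|_2\lesssim\|f\|_\cH$.

\subsection{Renormalization}
For $T\geq1$, let $M_T$ be the translation surface with coordinates
\[
X=Tx,\qquad Y=y/T.
\]
We call $\omega$ \emph{recurrent} if there are a compact set $\K$ in its stratum and an increasing sequence $T_j\to\infty$ such that
\begin{equation}\label{eq:rec}
M_{T_j}\in\K,\qquad T_{j+1}=T_j^{1+o(1)}.
\end{equation}
We assume this from now on. For small $\nu$, we let $T$ be the largest $T_j\leq\nu^{-1/3}$, so that $\kappa:=\nu T^3=T^{o(1)}$. The notation $a\lea b$ means $a\leq T^{o(1)}b$ as $\nu\to0$, uniformly in the functions and frequencies under consideration.

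Put $D=T^{-1}\nabla=(\de_X,T^{-2}\de_Y)$. In the time variable $s=t/T$, equation \eqref{eq:weak} reads
\begin{equation}\label{eq:renorm}
\int\rho\,\de_sf\,\bar\phi+\int\de_Yf\,\bar\phi+\kappa\int ADf\cdot D\bar\phi=0.
\end{equation}

The $L^p$ norms of a $1$-form $\zeta=\zeta_X\dd X+\zeta_Y\dd Y$ are taken on $M_T$. The Hodge norm $\|\cdot\|_{M_T}$ of a real cohomology class is the least $L^2$ norm of a representative. We set
\[
\Lambda=H^1(M;2\pi\Z)\subset H^1(M;\R).
\]
The following facts hold on every $N\in\K$, with constants that depend only on $\K$.
\begin{itemize}
\item[(G1)] For some $r>0$, the ball of radius $10r$ about each zero is an embedded cone that contains no other zero.
\item[(G2)] $N\setminus\Sigma$ is covered by boundedly many embedded open rectangles, with horizontal and vertical sides of length $\asymp1$ and with connected pairwise intersections. Call two rectangles adjacent if their intersection has area $\gtrsim1$. The adjacency graph is connected, and it contains closed chains of bounded length that represent a basis $\gamma_1,\dots,\gamma_{2g}$ of $H_1(M;\Z)$. Moreover $\|h\|_N\asymp\max_i|h(\gamma_i)|$.
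\item[(G3)] For $p<\infty$, $\|\psi-\int\psi\|_p\lesssim_p\|\dd\psi\|_2$. For closed forms, $\|[\zeta]\|_N\lesssim\|\zeta\|_1$.
\item[(G4)] Every $v\in L^2$ with $\int v=0$ can be written as $\de_XP+\de_YP'$, with $\|P\|_{H^1(N)}+\|P'\|_{H^1(N)}\lesssim\|v\|_2$.
\end{itemize}
For (G2) on a single surface, take small squares away from $\Sigma$, and half-squares that have a zero at the midpoint of a side. Such a cover persists on nearby surfaces, so compactness gives uniform constants. The first bound in (G3) follows from the same bound on the rectangles. The second follows by averaging a period over a band of parallel loops. For (G4), use the overlaps to split $v$ into mean-free pieces supported in the rectangles, and apply Bogovski\u{\i}'s right inverse of the divergence \cite{Bog} to each piece.

The next lemma is a twisted Poincar\'e inequality of parabolic type.

\begin{lemma}\label{lem:poinc}
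Let $N\in\K$, let $\vartheta$ be a closed real $1$-form in $L^2$, and let $f\in W^{1,p}$ for all $p<2$. On each rectangle $R$ of \emph{(G2)}, let $\Theta_R$ be a primitive of $\vartheta$ and set $\varphi_R=f\e^{-i\Theta_R}$. Assume that
\begin{equation}\label{eq:hyp}
\|\de_X\varphi_R\|_{L^1(R)}\leq\eps,\qquad\Big|\int_R\varphi_R\,\de_Y\psi\Big|\leq\eps\|\psi\|_{\rm Lip}
\end{equation}
for every $R$ and every Lipschitz $\psi$ that vanishes on $\de R$. Then
\[
\|f\|_1\,\dist_N([\vartheta],\Lambda)\lesssim\eps.
\]
If $\vartheta=0$, then $\|f-\int f\|_1\lesssim\eps$.
\end{lemma}

\begin{proof}
Fix a bump function $\chi$ with unit integral on the horizontal side of $R$, and set $G(Y)=\int\varphi_R\chi\,\dd X$. The first hypothesis gives $\|\varphi_R-G\|_{L^1(R)}\lesssim\eps$. The second, applied to $\psi=\chi(X)\eta(Y)$ with $|\eta'|\leq1$, shows by duality that $G$ is within $O(\eps)$ of a constant $c_R$ in $L^1$. Thus $\|\varphi_R-c_R\|_{L^1(R)}\lesssim\eps$.

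On the intersection of adjacent rectangles, $\Theta_R-\Theta_{R'}$ is a constant $t_{RR'}$, and so $|c_{R'}-\e^{it_{RR'}}c_R|\lesssim\eps$. This proves the last claim. It also shows that $|c_R|=\|f\|_1+O(\eps)$ for every $R$. Along the chain that represents $\gamma_i$, the constants $t_{RR'}$ add up to the period $\vartheta(\gamma_i)$. Hence $\|f\|_1\,|\e^{i\vartheta(\gamma_i)}-1|\lesssim\eps$, and (G2) concludes the proof.
\end{proof}

\subsection{The formula for the dissipation time}
Define
\[
Q=T^2\ \text{ in case (T)},\qquad Q=T\ \text{ in case (S)},\qquad\tilde\rho=\min\{\rho,T^4\}.
\]
Travel time along the streamlines is measured by $\rho\,\dd Y$, which in general is not closed. A \emph{time form} is a closed real $1$-form $\theta=\theta_T$ such that
\begin{equation}\label{eq:timeform}
\|\theta-\tilde\rho\,\dd Y\|_2\lea Q^{-1}.
\end{equation}
In case (T) we take $\theta=\dd Y$.

\begin{lemma}\label{lem:timeform}
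Time forms exist in case \emph{(S)}.
\end{lemma}

\begin{proof}
Use the Hodge decomposition on $M_T$ to write $\tilde\rho\,\dd Y=\theta+*\dd\psi$, with $\theta$ closed and $\int\psi=0$. For $p>1$, orthogonality and (G3) give
\[
\|\dd\psi\|_2^2=\Big|\int\psi\,\de_X\tilde\rho\Big|\lesssim_p\|\de_X\tilde\rho\|_p\|\dd\psi\|_2.
\]
By \eqref{eq:rho}, $\|\de_X\tilde\rho\|_p\lesssim_pT^{-1+8(p-1)/p}$. Since $p$ can be taken arbitrarily close to $1$, we obtain \eqref{eq:timeform}.
\end{proof}

For a translation surface $N$, a class $h\in H^1(M;\R)$ and a number $Q\geq1$, let
\begin{equation}\label{eq:delta}
\delta(N,h,Q)=\min\Big\{\frac{|\mu|}{Q}+\|\mu h-\xi\|_N:\ \mu\in\R,\ \xi\in\Lambda\setminus\{0\}\Big\}.
\end{equation}

\begin{theorem}[Dissipation time and lattice minimum]\label{thm:main}
Let $\omega$ be recurrent, and let $\theta$ be a time form. In both cases \emph{(T)} and \emph{(S)},
\[
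\tau_\nu=T^{1+o(1)}\,\delta_T^{-2},\qquad\text{where}\quad\delta_T=\delta(M_T,[\theta],Q).
\]
\end{theorem}

We record some preliminary bounds. By \eqref{eq:rho}, $\|\tilde\rho\|_2\lea1$. Hence
\begin{equation}\label{eq:theta}
\|\theta_X\|_2+\|\theta_Y-\tilde\rho\|_2+T^{-2}\|\theta_Y\|_2\lea Q^{-1},\qquad1\lesssim\|[\theta]\|_{M_T}\lea1.
\end{equation}
The lower bound holds because $\int\theta_Y=\int\rho+o(1)$ depends only on the class of $\theta$. In the period coordinates of (G2), the convex body
\[
\{\mu[\theta]+\zeta:\ |\mu|\leq Q\delta,\ \|\zeta\|_{M_T}\leq\delta\}
\]
has volume $\gtrsim Q\delta^{2g}$. By Minkowski's theorem,
\begin{equation}\label{eq:mink}
\delta_T\lesssim Q^{-1/(2g)}.
\end{equation}
In particular, a quantity that is $\lea\delta_T$ is negligible compared with a quantity that is $\gea1$.

\subsection{The lower bound}
We construct an approximate eigenfunction of the inviscid flow. We then compare the viscous and inviscid evolutions by means of the energy balance, in the manner of \cite{CKRZ,CZDE,FI}.

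\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Write $\delta=\delta_T$, and let $(\mu_0,\xi)$ attain the minimum. Since $\|\xi\|_{M_T}\gtrsim1$, we have $1\lea|\mu_0|\leq Q\delta$.

Let $\vartheta$ be the sum of $\mu_0\theta$ and the harmonic representative of $\xi-\mu_0[\theta]$. By \eqref{eq:theta},
\[
\|\vartheta_X\|_2+\|\vartheta_Y-\mu_0\tilde\rho\|_2\lea\delta.
\]
Choose $\mu$ so that $v=\vartheta_Y-\mu\tilde\rho$ has zero integral. Then $|\mu-\mu_0|+\|v\|_2\lea\delta$. Write $v=\de_XP+\de_YP'$ as in (G4), and replace $\vartheta$ by $\vartheta-\dd P'$. We now have
\[
[\vartheta]=\xi,\qquad\vartheta_Y=\mu\tilde\rho+\de_XP,\qquad\|\vartheta_X\|_2+\|P\|_{H^1(M_T)}\lea\delta,\qquad1\lea|\mu|\lea Q\delta.
\]
Because $\xi\in\Lambda$, the function $\varphi=\exp(i\int\vartheta)$ is well defined on $M$. It satisfies $|\varphi|=1$ and $\|D\varphi\|_2\lea\delta$.

For bounded $f\in H^1$, integration by parts gives
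\[
\int(\de_Yf-i\mu\rho f)\bar\varphi=-i\int P\,\de_X(f\bar\varphi)+i\mu\int(\tilde\rho-\rho)f\bar\varphi.
\]
The last term vanishes in case (T). In case (S) we have $\delta\gea T^{-1}$, so $|\mu|\,\|\rho-\tilde\rho\|_1\lea\delta T^{-3}\lea\delta^2$. Therefore
\begin{equation}\label{eq:quasi}
\Big|\int(\de_Yf-i\mu\rho f)\bar\varphi\Big|\lea\delta\|Df\|_2+\delta^2\|f\|_\infty.
\end{equation}
The choice $f=1$ shows that the mean of $\varphi$ is $o(1)$.

Now let $f$ solve \eqref{eq:renorm} with $f(0)=\varphi$. Then $|f|\leq1$, and the energy balance gives $\int_0^\infty\|Df\|_2^2\,\dd s\lea1$. Testing \eqref{eq:renorm} with $\varphi$ and using \eqref{eq:quasi}, we find
\[
\Big|\e^{i\mu s}\langle f(s),\varphi\rangle_\cH-\|\varphi\|_\cH^2\Big|\lea\delta\sqrt s+\delta^2s.
\]
For fixed $\eps>0$ and $s\leq T^{-\eps}\delta^{-2}$, the right-hand side is $o(1)$. The mean-free part of $f$ thus keeps a fraction $1-o(1)$ of its norm. It follows that $\tau_\nu\geq T^{1-\eps}\delta^{-2}$ for small $\nu$.
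\end{proof}

\subsection{The upper bound}\label{sub:upper}
We use the following theorem of Wei \cite{Wei}. If $L$ is an $m$-accretive operator on a Hilbert space, then
\[
\|\e^{-tL}\|\leq\e^{\pi/2-t\Psi},\qquad\Psi=\inf\{\|(L-i\lambda)f\|:\ \lambda\in\R,\ f\in D(L),\ \|f\|=1\}.
\]
We apply it on the mean-free subspace of $\cH$. Let $f$ be mean-free with $\|f\|_\cH=1$, and set
\[
\mu=T\lambda,\qquad F=T(L-i\lambda)f,\qquad\delta^2=\|F\|_\cH.
\]
It suffices to prove that $\delta_T\lea\delta$. We may therefore assume $\delta\leq\delta_T$, so that $\delta$ is bounded by a negative power of $T$. By definition,
\begin{equation}\label{eq:res}
\int(\de_Yf-i\mu\rho f)\bar\phi+\kappa\int ADf\cdot D\bar\phi=\int\rho F\bar\phi,\qquad\forall\phi\in H^1.
\end{equation}
With $\phi=f$, the real and imaginary parts give
\begin{equation}\label{eq:energy}
\|Df\|_2\lea\delta,\qquad|\mu|\lea T^2\delta.
\end{equation}
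With $\phi=\psi f$, where $\psi$ is real and Lipschitz, the real part gives
\begin{equation}\label{eq:mod}
\Big|\int|f|^2\de_Y\psi\Big|\lea\delta^2\|\psi\|_\infty+\delta\|D\psi\|_\infty.
\end{equation}
Hence Lemma \ref{lem:poinc} applies to $|f|^2$ with $\vartheta=0$, and yields
\begin{equation}\label{eq:flat}
\big\||f|^2-\|f\|_2^2\big\|_1\lea\delta.
\end{equation}
We also need
\begin{equation}\label{eq:two}
\|f\|_2\gea1,\qquad|\mu|\lea Q\delta.
\end{equation}
In case (T) these follow from the normalization and \eqref{eq:energy}. In case (S) they are Lemmas \ref{lem:mass} and \ref{lem:freq} below.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
By \eqref{eq:flat} and \eqref{eq:two}, $\|f\|_1\gea1$. We check \eqref{eq:hyp} for $\vartheta=\mu\theta$, with $\eps\lea\delta$. First, by \eqref{eq:theta},
\[
\|\de_X\varphi_R\|_{L^1(R)}\lesssim\|Df\|_2+|\mu|\,\|\theta_X\|_2\lea\delta.
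\]
Next, the choice $\phi=\psi\e^{i\Theta_R}$ in \eqref{eq:res}, with $\psi$ real, gives
\[
\int_R\varphi_R\,\de_Y\psi=i\mu\int_R(\theta_Y-\rho)\varphi_R\psi+\kappa\int_RADf\cdot D\bar\phi-\int_R\rho F\bar\phi.
\]
By \eqref{eq:theta} and \eqref{eq:two}, $\|D\phi\|_2\lea\|\psi\|_{\rm Lip}$ and $|\mu|\,\|\theta_Y-\tilde\rho\|_2\lea\delta$. By \eqref{eq:rho} and the Cauchy--Schwarz inequality, $\int(\rho-\tilde\rho)|f|\lesssim T^{-2}$. So the right-hand side is $\lea\delta\|\psi\|_{\rm Lip}$.

Lemma \ref{lem:poinc} now provides $\xi\in\Lambda$ with $\|\mu[\theta]-\xi\|_{M_T}\lea\delta$. If $\xi\neq0$, this and \eqref{eq:two} show that $\delta_T\lea\delta$, as required.

Suppose that $\xi=0$. Then $|\mu|\lea\delta$ by \eqref{eq:theta}. Hence \eqref{eq:res} shows that $f$ itself satisfies \eqref{eq:hyp} with $\vartheta=0$ and $\eps\lea\delta$. It follows that $\|f-c\|_1\lea\delta$ for a constant $c$ with $1\lea|c|\lesssim1$. Since $\int\rho f=0$, for every $K\geq1$ we have
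\[
|c|\lesssim\Big|\int\rho(f-c)\Big|\leq K\|f-c\|_1+\int_{\{\rho>K\}}\rho\,(|f|+|c|)\lea K\delta+K^{-1/2}.
\]
Taking $K=\delta_T^{-1/2}$ contradicts $|c|\gea1$. Thus $\xi\neq0$, and the theorem follows.
\end{proof}

\section{Estimates near the saddles}\label{sec:saddles}
In this section we prove \eqref{eq:two} in case (S). We keep the notation of Section \ref{sub:upper}, and use only \eqref{eq:res}--\eqref{eq:flat}.

\subsection{No concentration of mass}
The weight $\rho$ is unbounded, so we must exclude that $f$ concentrates at a saddle.

\begin{lemma}\label{lem:mass}
We have $\|f\|_2\gea1$.
\end{lemma}

\begin{proof}
Let $\sigma=T^{-2}$. Near a zero, the function
\[
\psi_0=\operatorname{arsinh}\frac{y}{\sqrt{x^2+\sigma^2}}
\]
satisfies $\de_y\psi_0=(\sd^2+\sigma^2)^{-1/2}$, $|\psi_0|\lesssim\log T$ and $|D\psi_0|\lesssim T$. Multiply it by a fixed cut-off function, insert the product in \eqref{eq:mod}, and divide by $T$. After summing over the zeros, we obtain
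\[
\int_{\{\sd\geq\sigma\}}\rho|f|^2\lea\|f\|_2^2+\delta.
\]
The set $\{\sd<\sigma\}$ has smooth area $O(\sigma)$. By H\"older's inequality and the embeddings $H^1(M)\subset L^p(M)$ for all $p<\infty$,
\[
\int_{\{\sd<\sigma\}}\rho|f|^2\lea\sigma\big(1+\|\nabla f\|_2^2\big)\lea T^{-2}+\delta^2.
\]
The two integrals add up to $1$, which proves the lemma.
\end{proof}

\subsection{Shear at a saddle}
The time needed to pass a saddle is logarithmic in the distance from the separatrix. This forces the frequency $\lambda=\mu/T$ to be small.

\begin{lemma}\label{lem:freq}
We have $|\lambda|\lea\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, $|\lambda|\leq T$ for small $\nu$. Fix a zero, and work in an embedded rectangle $\{0<X<r,\ |Y|<2r\}$ of $M_T$ that has this zero at the origin. Set
\[
\epsilon=(\log T)^{-2},\qquad\ell=r\min\{1,\lambda^{-2}\},\qquad W=(\epsilon,2\epsilon)\times(-\ell,\ell).
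\]
Note that $\ell\geq rT^{-2}$. Fix a smooth function $\chi\geq0$, compactly supported in $(0,1)$ and with unit integral.

\smallskip
\noindent\emph{Step 1: the phase.} Let $\Phi(X,Y)=\mu\int_0^Y\rho\,\dd Y'$, so that
\[
\de_X\Phi=\frac\lambda T\int_0^y\de_x\rho\,\dd y'.
\]
Fix a small $y_0>0$. The part of this integral with $|y'|\leq y_0$ is described by \eqref{eq:rhox}.

On the part of the rectangle where $|y|\geq y_0$, we claim that $\sd\geq r/T$. Indeed, a shorter segment ending in $\Sigma$ would have length less than $r$ in $M_T$. By (G1) it would be the radial segment to the origin, whose original length is at least $y_0$.

Consequently, on that part $\sd$ varies by a bounded factor along each horizontal segment of the rectangle. Averaging over these segments, we get
\[
\frac1T\int_{y_0\leq|y'|\leq rT}|\de_x\rho|\,\dd y'\lesssim\int_{\{\sd\geq r/T\}}\sd^{-2}\lesssim\log T=o(1/\epsilon).
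\]
Together with \eqref{eq:rhox}, this shows that on $W$
\begin{equation}\label{eq:phase}
\de_X\Phi=-\frac{c_0\lambda}{X}\Big(\frac{y}{\sqrt{x^2+y^2}}+o(1)\Big).
\end{equation}
If $|Y|\geq\ell/2$, then $|y|\geq r/(2T)\gg x$, and the bracket equals $\operatorname{sgn}Y+o(1)$.

On $W$ we also have $\sd\geq\epsilon/T$. Hence $\rho$ varies by a bounded factor along the horizontal segments of $W$, and for every $X\in(\epsilon,2\epsilon)$
\begin{equation}\label{eq:rhoW}
\sup_{|Y|<\ell}\rho\lea T,\qquad\int_{-\ell}^\ell\rho\,\dd Y\lesssim\frac1\epsilon\int_W\rho\lea1.
\end{equation}

\smallskip
\noindent\emph{Step 2: the mass in $W$.} Let $\eta(Y)$ be the piecewise linear function that rises from $0$ to $1$ on $[-\ell,\ell]$, equals $1$ on $[\ell,r]$, and falls to $0$ on $[r,2r]$. Apply \eqref{eq:mod} to $\psi=\chi(X/\epsilon-1)\eta(Y)$, for which $\|D\psi\|_\infty\lea1$. By \eqref{eq:flat} and Lemma \ref{lem:mass}, the contribution of $r<Y<2r$ is $\gea1$ in absolute value. Therefore
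\begin{equation}\label{eq:massW}
\int_W|f|^2\gea\ell.
\end{equation}

\smallskip
\noindent\emph{Step 3: a local estimate.} Let $J=\lceil K\max\{1,|\lambda|\}\rceil$, where $K$ is a large constant, and put
\[
\beta=|\lambda|/J\asymp\min\{1,|\lambda|\}.
\]
Cut $W$ into $J$ rectangles of width $w=\epsilon/J$. Then $w^2=T^{o(1)}\ell$. Let $R=(X_0,X_0+w)\times(-\ell,\ell)$ be one of them, with coordinates $X=X_0+wp$ and $Y=\ell q$. Define
\[
\varphi=f\e^{-i\Phi(X_0,Y)},\qquad\Xi=\Phi(X,Y)-\Phi(X_0,Y),\qquad E^2=\frac{\ell}{|R|}\int_R\big(|Df|^2+\rho|F|^2\big),
\]
and
\[
G_j(q)=\int_0^1\varphi\,\e^{-i\Xi}\chi^{(j)}(p)\,\dd p,\qquad j=0,1.
\]
By \eqref{eq:phase}, $|\Xi|+|\de_p\Xi|\lesssim\beta\leq1/K$, with a constant independent of $K$. Moreover $|\de_p\Xi|\gtrsim\beta$ for $|q|\geq1/2$, with opposite signs for $q\geq1/2$ and $q\leq-1/2$.

Test \eqref{eq:res} with $\phi=\chi^{(j)}(p)\eta(q)\e^{i\Phi}$, where now $\eta\in H^1_0(-1,1)$ is real and $\|\eta'\|_{L^2}\leq1$. Since $\de_Y\Phi=\mu\rho$, the first integral in \eqref{eq:res} equals $-w\int G_j\eta'\,\dd q$. By \eqref{eq:rhoW},
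\[
|D\phi|\lea\frac1w+\frac{|\eta'|}{T^2\ell}+|\lambda|\lea\ell^{-1/2}(1+|\eta'|).
\]
The Cauchy--Schwarz inequality and \eqref{eq:rhoW} then give $|\int G_j\eta'\,\dd q|\lea E$. By duality there are constants $k_0,k_1$ such that
\begin{equation}\label{eq:Gj}
\|G_j-k_j\|_{L^2(-1,1)}\lea E.
\end{equation}

Let $m(q)=\int_0^1\varphi\,\dd p$ and $n(q)=\|\de_p\varphi(\cdot,q)\|_{L^2(0,1)}$, so that $\|n\|_{L^2}\lea E$. Then
\[
G_0=m\int_0^1\e^{-i\Xi}\chi\,\dd p+O(n),\qquad G_1=im\int_0^1\de_p\Xi\,\e^{-i\Xi}\chi\,\dd p+O(n).
\]
For large $K$ it follows that $|m|\lesssim|G_0|+n$ and $G_1=iz(q)G_0+O(n)$. Here $|z|\lesssim\beta$, while $|\operatorname{Re}z|\gtrsim\beta$ on $q\geq1/2$ and on $q\leq-1/2$, with opposite signs. By \eqref{eq:Gj}, $\|k_1-izk_0\|_{L^2}\lea E$. Averaging over these two intervals and subtracting, we obtain $\beta|k_0|\lea E$. Hence $\beta\|\varphi\|_{L^2(\dd p\,\dd q)}\lea E$, that is,
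\[
\beta^2\int_R|f|^2\lea\ell\int_R\big(|Df|^2+\rho|F|^2\big).
\]

Finally we sum over the $J$ rectangles and use \eqref{eq:massW}. This gives $\min\{1,|\lambda|\}\lea\delta$. Since $\delta$ is bounded by a negative power of $T$, the lemma follows.
\end{proof}

\section{Translation flows}\label{sec:flat}
In case (T), it remains to estimate $\delta(M_T,[\dd Y],T^2)$. We begin with a fact about lattices.

\subsection{Lattice points near an algebraic subspace}
Fix a norm on $H^1(M;\R)$. We say that a subspace $E$ has \emph{type} $(e,k)$ if it has dimension $e$, it is defined over a number field $\mathbf k\subset\R$ of degree $k$, and its $k$ Galois conjugates are linearly independent. Their sum is then the complexification of a rational subspace $V\supset E$ of dimension $n=ek$.

\begin{lemma}\label{lem:count}
Let $E$ have type $(e,k)$. For small $\delta>0$ and $R\geq1$,
\[
\#\{\xi\in\Lambda\setminus\{0\}:\ \|\xi\|\leq R,\ \dist(\xi,E)\leq\delta\}\lesssim(R\delta^{k-1})^e.
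\]
\end{lemma}

\begin{proof}
Since $V$ is rational and $\delta$ is small, every such $\xi$ lies in $V$. Choose a basis $v_1,\dots,v_e$ of $E$ defined over $\mathbf k$. Then
\[
\xi=2\pi\sum_\sigma\sum_j\sigma(c_j)\sigma(v_j),
\]
where $\sigma$ runs over the embeddings of $\mathbf k$, and the $c_j$ lie in a fixed fractional ideal. The conditions on $\xi$ imply $|c_j|\lesssim R$, and $|\sigma(c_j)|\lesssim\delta$ for $\sigma\neq{\rm id}$.

The field norm of a non-zero element of the ideal is bounded below in absolute value. So distinct admissible values of $c_j$, one of which is $0$, differ by $\gtrsim\delta^{1-k}$. If $R\delta^{k-1}$ is small, only $0$ is admissible. Otherwise there are $O(R\delta^{k-1})$ admissible values for each $j$.
\end{proof}

Minkowski's theorem in $V$ improves \eqref{eq:mink}. If $h\in E$, $\|h\|\asymp1$ and $\|\cdot\|_N\asymp\|\cdot\|$, then
\begin{equation}\label{eq:mink2}
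\delta(N,h,Q)\lesssim Q^{-1/n}.
\end{equation}

\subsection{Typical surfaces}
Let $\mathbb P$ be an ergodic $SL_2(\R)$-invariant probability measure on a stratum of unit-area surfaces. By Eskin and Mirzakhani \cite{EM}, $\mathbb P$ is affine. In period coordinates it is obtained from Lebesgue measure on the complexification of a real subspace of $H^1(M,\Sigma;\R)$, by rescaling to unit area. Let $E$ be the image of this subspace in $H^1(M;\R)$. By Wright \cite{Wright}, $E$ has type $(e,k)$, where $k$ is the degree of the field of definition. Set
\[
n(\mathbb P)=ek.
\]
For the Masur--Veech measure on a component of a stratum, $E=H^1(M;\R)$ and $n=2g$.

\begin{proposition}\label{prop:BC}
For $\mathbb P$-almost every $\omega$, condition \eqref{eq:rec} holds with $T_j\in\e^{\mathbb N}$. Along this sequence, for $Q=T$ and for $Q=T^2$,
\[
\delta(M_T,[\dd Y],Q)=Q^{-1/n+o(1)},\qquad n=n(\mathbb P).
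\]
\end{proposition}

\begin{proof}
Cover the support of $\mathbb P$, up to a null set, by countably many compact sets $\K$, each contained in one period chart as above. The map $\omega\mapsto M_{\e}$ preserves $\mathbb P$. By Birkhoff's theorem, almost every point of $\K$ returns to $\K$ with a positive frequency. This gives \eqref{eq:rec}. The upper bound is \eqref{eq:mink2}.

On $\K$, the imaginary part of the holomorphic form has a class $h\in E$ of norm $\asymp1$. Its direction has a bounded density on the unit sphere of $E$. For a fixed $\xi\neq0$, the line $\R h$ therefore passes within $O(\delta)$ of $\xi$ with probability $O((\delta/\|\xi\|)^{e-1})$. If $\delta(N,h,Q)\leq\delta$ and $\delta$ is small, this happens for some $\xi$ with $1\lesssim\|\xi\|\lesssim Q\delta$. Summing over dyadic values $R$ of $\|\xi\|$ and using Lemma \ref{lem:count}, we get
\[
\mathbb P\{N\in\K:\ \delta(N,h,Q)\leq\delta\}\lesssim\sum_{R\lesssim Q\delta}(R\delta^{k-1})^e(\delta/R)^{e-1}\lesssim Q\delta^n.
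\]
Take $\delta=Q^{-1/n-\eps}$. The right-hand side is then summable over $T\in\e^{\mathbb N}$. The invariance of $\mathbb P$ and the Borel--Cantelli lemma give the lower bound.
\end{proof}

We now apply Theorem \ref{thm:main} with $Q=T^2$ and $T=\nu^{-1/3+o(1)}$.

\begin{theorem}[Translation flows]\label{thm:flat}
For $\mathbb P$-almost every $\omega$ and every $A$, the dissipation time in case \emph{(T)} is
\[
\tau_\nu=\nu^{-\frac{n+4}{3n}+o(1)},\qquad n=n(\mathbb P).
\]
In particular, $\tau_\nu=\nu^{-\frac{g+2}{3g}+o(1)}$ for almost every surface in any stratum of genus $g$.
\end{theorem}

\begin{corollary}[Veech surfaces]\label{cor:veech}
On a Veech surface whose trace field has degree $k$, the flow in almost every direction satisfies $\tau_\nu=\nu^{-\frac{k+2}{3k}+o(1)}$.
\end{corollary}

\begin{proof}
The $SL_2(\R)$-orbit of $\omega$ carries an invariant probability measure with $e=2$, and its field of definition is the trace field. So the conclusion holds for the vertical flow of $B\omega$ and all $A$, for Haar-almost every $B\in SL_2(\R)$. A triangular matrix that preserves the upward direction changes only $A$ and the unit of time. The set of good $B$ is thus invariant under left multiplication by such matrices. By the Iwasawa decomposition, it contains almost every rotation.
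\end{proof}

\subsection{Pseudo-Anosov directions}
Periodic Teichm\"uller geodesics give explicit examples.

\begin{theorem}[Pseudo-Anosov directions]\label{thm:pA}
Suppose that $\omega$ has an affine automorphism with derivative $\operatorname{diag}(T_0,T_0^{-1})$, where $T_0>1$ has degree $n$ over $\Q$. Then in case \emph{(T)} we have $\tau_\nu=\nu^{-\frac{n+4}{3n}+o(1)}$.
\end{theorem}

\begin{proof}
For $T_j=T_0^j$, the surface $M_{T_j}$ is isomorphic to $M_1$. Hence \eqref{eq:rec} holds, and $\delta_T=\delta(M_1,[\dd y],T^2)$. The class $[\dd y]$ is an eigenvector of the integer matrix induced by the automorphism, and its eigenvalue $T_0^{-1}$ is simple \cite{McM}. So $E=\R[\dd y]$ is defined over $\Q(T_0)$. Its Galois conjugates belong to distinct eigenvalues, so $E$ has type $(1,n)$.

Lemma \ref{lem:count} with $R\asymp Q\delta_T$ gives $Q\delta_T^n\gtrsim1$, and \eqref{eq:mink2} gives the reverse bound. We conclude by Theorem \ref{thm:main}.
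\end{proof}

\section{Smooth flows}\label{sec:smooth}
Let $g\geq2$, and let $u$ be a smooth minimal field that preserves the area form $\Omega$ and has non-degenerate zeros. Let $\Sigma$ be its zero set, and $\alpha=-\iota_u\Omega$ its flux form.

\subsection{Typical flux and time change}
Choose smooth closed $1$-forms $\beta_a$ that vanish near $\Sigma$, depend linearly on $a\in H^1(M,\Sigma;\R)$, and represent $a$. For small $a$ and $b$, set
\begin{equation}\label{eq:family}
\alpha_a=\alpha+\beta_a,\qquad\Omega_{a,b}=\Omega+\alpha_a\wedge\beta_b,\qquad\iota_{u_{a,b}}\Omega_{a,b}=-\alpha_a.
\end{equation}
The field $u_{a,b}$ is smooth and preserves $\Omega_{a,b}$, and $u_{0,0}=u$. The parameter $a$ changes the flux between the saddles and through the cycles. Lebesgue measure in $a$ is the usual notion of typicality for these flows \cite{Katok73,U11}. The parameter $b$ keeps the streamlines fixed, and adds $\int\beta_b$ to the travel time along them.

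\begin{theorem}[Smooth flows]\label{thm:smooth}
For Lebesgue-almost every $(a,b)$ near $0$, and every smooth metric with area form $\Omega_{a,b}$, the dissipation time of $u_{a,b}$ is
\[
\tau_\nu=\nu^{-\frac{g+1}{3g}+o(1)}.
\]
The lower bound holds for almost every $a$ and every $b$.
\end{theorem}

\begin{remark}
The metric can be kept fixed. By Moser's theorem \cite{Moser}, a smooth family of diffeomorphisms pulls $\Omega_{a,b}$ back to constant multiples of $\Omega$. It turns \eqref{eq:family} into a family of divergence-free fields through $u$ on the original Riemannian surface, and the theorem applies to this family.
\end{remark}

By minimality, every regular point lies on a closed transversal. By Calabi's theorem \cite{Calabi}, $\alpha$ is then harmonic for some smooth metric. Thus $\alpha=\operatorname{Re}\omega_0$, where $\omega_0$ is holomorphic with simple zeros. The forms $\omega_0+\beta_a+i\beta_c$, for small $(a,c)$, fill a period chart of the stratum.

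By Fubini's theorem, for almost every $a$ we can choose $c$ so that $\omega=\omega_0+\beta_a+i\beta_c$ has the following two properties, once rescaled to unit area. The rescaling multiplies the vector field by a constant, which does not affect the exponent.
\begin{itemize}
\item[(i)] The conclusion of Proposition \ref{prop:BC} holds with $n=2g$.
\item[(ii)] There are a basis $e_1,\dots,e_{2g}$ of $H^1(M;\R)$ and numbers $\chi_i$ such that, uniformly in the coefficients,
\[
\Big\|\sum c_ie_i\Big\|_{M_T}=T^{o(1)}\max_i|c_i|T^{\chi_i}.
\]
\end{itemize}
Property (ii) is Oseledets' theorem for the Kontsevich--Zorich cocycle. We fix such $a$ and $\omega$, and we are then in case (S). If $\rho$ is the weight for $b=0$, the weight for general $b$ is $\rho+\beta_b(\de_y)$.

\subsection{The class of the time form}
Let $\theta_T$ be the time form for $b=0$ given by Lemma \ref{lem:timeform}, and put $h_T=T[\theta_T]$. Since
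\[
T^{-1}\beta_b=\beta_b(\de_y)\,\dd Y+T^{-2}\beta_b(\de_x)\,\dd X,
\]
the form $\theta_T+T^{-1}\beta_b$ is a time form for the parameter $b$. The minimum in Theorem \ref{thm:main} is therefore $\Delta_T(h_T+[\beta_b])$, where
\[
\Delta_T(h)=\min\big\{|\lambda|+\|\lambda h-\xi\|_{M_T}:\ \lambda\in\R,\ \xi\in\Lambda\setminus\{0\}\big\}.
\]
If $h$ is changed by a class of norm $\lea1$ on $M_T$, then $\Delta_T(h)$ changes by a factor $T^{o(1)}$. This allows us to replace $h_T$ by a class that is not large on the original surface $M_1$.

\begin{lemma}\label{lem:class}
There are classes $k_T$ with $\|k_T\|_{M_1}\lea1$ and $\|k_T-h_T\|_{M_T}\lea1$.
\end{lemma}

\begin{proof}
By \eqref{eq:timeform} and \eqref{eq:rho}, the form $T\theta_T-\rho\,\dd y$ has $L^1$ norm $\lea1$ on $M_T$. By \eqref{eq:rec} and (G3), the increments $d_j=h_{T_{j+1}}-h_{T_j}$ satisfy $\|d_j\|_{M_{T_j}}\leq T_j^{o(1)}$.

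Write $d_j=d_j^++d_j^-$, where $d_j^+$ lies in the span of the $e_i$ with $\chi_i\geq0$, and $d_j^-$ in the span of the others. By (ii), for $T_j\leq T$ we have $\|d_j^+\|_{M_1}\lea1$ and $\|d_j^-\|_{M_T}\lea1$. There are at most $\log T$ such indices. Hence $k_T=h_{T_1}+\sum_{T_j<T}d_j^+$ has both properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
By (i), $\Delta_T([\dd y])=T^{-1/(2g)+o(1)}$. We transfer this bound from $[\dd y]$ to most classes near $k_T$. The tool is the quantitative non-divergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}, in the following special case.

Let $B\subset\R^n$ be a ball, and let $h\mapsto S_h$ be an affine family of $n\times n$ matrices that are invertible on $3^nB$. Let $0<\eps\leq\varrho\leq1/n$, and suppose that
\[
\sup_{h\in B}\operatorname{covol}(S_h\Gamma)\geq\varrho
\]
for every non-zero primitive subgroup $\Gamma\subset\Z^n$. Then the set of $h\in B$ for which $S_h\Z^n$ has a non-zero vector shorter than $\eps$ has measure at most $C(\eps/\varrho)^c|B|$. The constants $C,c>0$ depend only on $n$.

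\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The lower bound on $\tau_\nu$ follows, for every $b$, from Theorem \ref{thm:main} and \eqref{eq:mink}. For the upper bound we must show that, for almost every $b$,
\begin{equation}\label{eq:goal}
\Delta_T(k_T+[\beta_b])\gea T^{-1/(2g)}.
\end{equation}

Let $\pi(h)=\int\dd x\wedge h$. Then $|\pi(h)|\leq T^{-1}\|h\|_{M_T}$, $\pi([\dd y])=1$ and $\pi(k_T)=\int\rho+o(1)$. Define
\[
S_h\xi=T^{1/(2g)}\big(\pi(\xi),\ \pi(h)\xi-\pi(\xi)h\big)\in\R\times\ker\pi,
\]
where $\ker\pi$ carries the Euclidean norm $\|\cdot\|_{M_T}$. The map $S_h$ is affine in $h$, and it is invertible when $\pi(h)\neq0$.

Assume that $\pi(h)\asymp1$ and $\|h\|_{M_1}\lea1$, so that $\|h\|_{M_T}\lea T$. We claim that
\begin{equation}\label{eq:short}
\min_{\xi\in\Lambda\setminus\{0\}}|S_h\xi|=T^{1/(2g)+o(1)}\Delta_T(h).
\end{equation}
One inequality follows from the choice $\lambda=\pi(\xi)/\pi(h)$. For the other, write $\xi=\lambda h+\zeta$. Then
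\[
T^{-1/(2g)}S_h\xi=\big(\lambda\pi(h)+\pi(\zeta),\ \pi(h)\zeta-\pi(\zeta)h\big),
\]
and this vector has norm $\lea|\lambda|+\|\zeta\|_{M_T}$.

By (i) and \eqref{eq:short}, every non-zero vector of $S_{[\dd y]}\Lambda$ has length $\gea1$. By Minkowski's theorem, $\operatorname{covol}(S_{[\dd y]}\Gamma)\gea1$ uniformly over the non-zero subgroups $\Gamma\subset\Lambda$.

Let $B_0\subset H^1(M;\R)$ be a ball about $0$, so small that $\pi\asymp1$ on $k_T+3^{2g}B_0$. The square of $\operatorname{covol}(S_h\Gamma)$ is a polynomial in $h$ of degree at most $4g$. By Lemma \ref{lem:class}, the point $[\dd y]$ is at distance $\lea1$ from $k_T+B_0$ in the fixed norm $\|\cdot\|_{M_1}$. The value of such a polynomial at $[\dd y]$ is therefore $\lea$ its supremum on that ball. Hence
\[
\sup_{h\in k_T+B_0}\operatorname{covol}(S_h\Gamma)\gea1.
\]
Fix $\eta>0$. By the non-divergence theorem and \eqref{eq:short},
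\[
\big|\{v\in B_0:\ \Delta_T(k_T+v)\leq T^{-1/(2g)-\eta}\}\big|\leq T^{-c\eta+o(1)}.
\]
This is summable over $T=T_j\in\e^{\mathbb N}$. The linear map $b\mapsto[\beta_b]$ is onto $H^1(M;\R)$, so the Borel--Cantelli lemma gives \eqref{eq:goal} for almost every $b$ near $0$. The radius of $B_0$ can be chosen uniformly for small $(a,c)$.

Theorem \ref{thm:main} now gives $\tau_\nu=T^{1+1/g+o(1)}$ for every $A$, and $T=\nu^{-1/3+o(1)}$. Fubini's theorem in $(a,b)$ completes the proof.
\end{proof}

\end{document}
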